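# The local Langlands correspondence in families for classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Dat, Helm, Kurinczuk and Moss on the local Langlands correspondence in families for quasi-split unitary, symplectic and special orthogonal $p$-adic groups, at every prime $\ell\ne p$. For an arbitrary quasi-split group we reduce the conjecture to statements about complex representations.

## 1. Introduction

Let $F/\mathbb Q_p$ be a finite extension with residue cardinality $q$, and let $\ell\neq p$ be a prime. Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$ and put $\Lambda=\overline{\mathbb Z}_\ell\subset\mathbb C$. Let $G$ be a quasi-split connected reductive group over $F$, with a Whittaker datum $(U,\psi)$. We also write $G$ for $G(F)$. Consider three rings:

- $R_G=\mathcal O(\mathrm{Par}_G)^{\hat G}$, where $\mathrm{Par}_G$ is the $\Lambda$-scheme of Langlands parameters [DHKM1, FS];
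- $\mathfrak Z_G$, the centre of the category of smooth $\Lambda[G]$-modules;
- $E_G=\operatorname{End}_G(\Gamma_G)$, where $\Gamma_G=\text{c-Ind}_U^G\psi$ is the Gelfand–Graev representation over $\Lambda$.

**Conjecture** (local Langlands in families, [DHKM2, Conj. 1.1]). *The semisimple local Langlands correspondence is interpolated by a homomorphism $R_G\to\mathfrak Z_G$, and the composite $R_G\to E_G$ is an isomorphism.*

In [DHKM2] this is stated over $\mathbb Z[\sqrt q^{\,-1}]$. It says that generic representations satisfy exactly the same congruences as their parameters.

### Previous results

- For $GL_n$, Helm and Moss [He, HM] proved the conjecture, and with it the conjecture of Emerton and Helm [EH]. Their proof uses the theory of gamma factors in families begun in [Mo].
- For unitary, symplectic and odd orthogonal groups, [DHKM2] proves it after inverting an integer divisible by all non-banal primes. These are the primes at which congruences between Bernstein components occur.
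- Fargues and Scholze [FS] construct a map $R_G\to\mathfrak Z_G$ when $\ell\nmid|\pi_1(\hat G)_{\rm tors}|$. By [DHKZ], it agrees with the classical correspondence for unitary and special orthogonal groups.
- Girsch and Kurinczuk [GK] construct an integral transfer $E_{GL_N}\to E_G$ for classical groups, and leave its image open.

### New results

**Theorem 1.** *Let $G$ be a quasi-split unitary, symplectic or special orthogonal group over $F$. The conjecture holds over $\overline{\mathbb Z}_\ell$ for every $\ell\ne p$. For unitary, symplectic and odd orthogonal groups it holds over $\mathbb Z[\sqrt q^{\,-1}]$.*

Both $p=2$ and $\ell=2$ are allowed. For even orthogonal groups we use the Fargues–Scholze correspondence, which refines the semisimplification of Arthur's. Like [DHKM2], we take as given the endoscopic classification [Ar, Mok].

Theorem 1 rests on a result for all groups. For a standard Levi subgroup $M$, including $M=G$, let $Q_M=\mathrm{Par}_{M,\mathbb C}/\!/\hat M$. Let $\Omega_M$ be the union of the $\psi$-generic components of the complex Bernstein variety. Then $R_M\subset\mathcal O(Q_M)$ and $E_M\subset\mathcal O(\Omega_M)$.

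**Theorem 2.** *Let $G$ be any quasi-split group. Assume the following for every standard Levi subgroup $M$.*

- **(H1)** *We are given isomorphisms $\Omega_M\cong Q_M$, compatible with parabolic induction and unramified twists.*
- **(H2)** *Under these isomorphisms, $R_M\subset E_M$.*
- **(H3)** *The Hiraga–Ichino–Ikeda formula for the Plancherel measure holds for generic representations of $M$, in the sense of §2.2.*

*Then $R_G=E_G$.*

The Fargues–Scholze correspondence always satisfies (H2), by Lemma 5.1. So for the remaining groups only the characteristic zero statements (H1) and (H3) are missing. We do not prove those here.

### Method

Hypothesis (H2) gives one inclusion, and the problem is to prove the other. In §3 we construct integral functions on the parameter space, by taking traces of Frobenius on partial Grothendieck–Springer resolutions. They form a triangular basis in characteristic zero, and their leading coefficients range over finite complete intersection $\Lambda$-algebras. Such an algebra is self-dual for its residue pairing. The weights in that pairing turn out to be Plancherel masses, up to units. Since the Plancherel measure is integral on $E_M$, self-duality forces the leading coefficients of any element of $E_G$ to be integral.

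Trace forms were used for the analogous problem over finite fields by Li and Shotton [LS]. The view of tame parameters as Frobenius fixed points on an adjoint quotient is familiar from [Zh].

## 2. Plancherel masses

We use the finite Galois form of ${}^LG$, and write $\mathrm{Fr}$ for an arithmetic Frobenius. Haar measures are normalized as in [HII, BP2]. The volume of an open pro-$p$ subgroup is then a rational power of $p$, hence a unit of $\Lambda$.

### 2.1. Gelfand–Graev representations

We use three known facts.

- **(G1)** $\Gamma_G$ is the direct sum of its depth components, and each is finitely generated and projective [DHKM2, §5].
- **(G2)** The Bernstein centre induces an isomorphism $\mathcal O(\Omega_G)\cong\operatorname{End}(\Gamma_G\otimes\mathbb C)$ [BH].
- **(G3)** For a standard parabolic $MN$, integration over the opposite radical $\bar N$ identifies the Jacquet module of $\Gamma_G\otimes\mathbb C$ with $\Gamma_M\otimes\mathbb C$ [BH].

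Thus $E_G$ consists of the functions on $\Omega_G$ that preserve the lattice $\Gamma_G$.

**Lemma 2.1.** *Pullback along $\Omega_M\to\Omega_G$ maps $E_G$ into $E_M$. The ring $E_M$ is stable under twisting by unramified characters with values in $\Lambda^\times$.*

*Proof.* The map in (G3) sends $\Gamma_G$ into $\Gamma_M$. It is surjective, as one sees using functions supported in the open set $NM\bar N$. The centre acts on Jacquet modules through the stated pullback, which gives the first claim. The second follows from $\Gamma_M\otimes\chi\cong\Gamma_M$. ∎

For a component $\mathfrak s$ of $\Omega_G$, let $1_{\mathfrak s}$ be its characteristic function. Let $m(\mathfrak s)$ be the Plancherel measure of the set of $\psi$-generic tempered representations with cuspidal support in $\mathfrak s$.

**Lemma 2.2.** *If a finite sum $z=\sum z_{\mathfrak s}1_{\mathfrak s}$, with $z_{\mathfrak s}\in\mathbb C$, lies in $E_G$, then $\sum z_{\mathfrak s}m(\mathfrak s)\in\Lambda$.*

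*Proof.* By (G1), $z$ is supported on a summand of $\Gamma_G$ that is also a summand of $\Lambda[G/K]^r$, for some open pro-$p$ subgroup $K$. Extended by zero, $z$ becomes a matrix $(h_{ij})$ of $\Lambda$-valued Hecke functions. For irreducible tempered $\pi$,
$$\sum_i\operatorname{tr}\pi(h_{ii})=z(\pi)\dim\operatorname{Hom}_G(\Gamma_G,\pi).$$
Since $\pi^\vee\cong\bar\pi$, the dimension is $1$ if $\pi$ is $\psi$-generic and $0$ otherwise. The Plancherel formula now gives $\sum z_{\mathfrak s}m(\mathfrak s)=\sum_ih_{ii}(1)\in\Lambda$. ∎

### 2.2. The hypothesis (H3)

Consider parameters $\xi:W_F\times SL_2(\mathbb C)\to{}^LG$ that are bounded on $W_F$. For almost all $\xi$, the group $Z_{\hat G}(\xi)^\circ$ is a torus. Multiplying $\xi(\mathrm{Fr})$ by elements of the maximal compact subgroup of this torus parametrizes the nearby conjugacy classes. Let $d\xi$ be the measure given locally by the Haar probability measure of that compact torus. The Hiraga–Ichino–Ikeda measure is
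$$\frac{|\gamma^*(0,\mathrm{Ad}\circ\xi)|}{|\pi_0Z_{\hat G}(\xi)|}\,d\xi. \tag{2.1}$$
Here $\mathrm{Ad}$ is the representation on $\hat{\mathfrak g}$, and $\gamma^*(0)=(\zeta_F(s)^r\gamma(s))|_{s=0}$, where $r$ is the order of vanishing. This is the normalization of [BP2, §1.3].

Hypothesis (H3) for $G$ says that the measure (2.1), and the Plancherel measure restricted to $\psi$-generic representations, have the same image on $Q_G=\Omega_G$.

### 2.3. The mass formula

The variety $Q_G$ is normal, and its points are the semisimple parameters $\phi$. Put
$$L=Z_{\hat G}(\phi(I_F))^\circ,\qquad \Pi=\pi_0Z_{\hat G}(\phi(I_F)),\qquad \tau_0=\phi(\mathrm{Fr}).$$
The component $\mathfrak s$ containing $\phi$ is obtained by fixing $\phi|_{I_F}$ and letting the image of Frobenius vary in $L\tau_0$ [DHKM1, §6.3].

Choose homogeneous polynomial generators of $\mathbb C[\mathfrak l]^L$ that are eigenvectors for $\tau_0$. Let $d_i$ be their degrees and $\epsilon_i$ their eigenvalues. Define
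$$\eta^\circ(L,\tau_0)=\prod_i(1-\epsilon_iq^{d_i}),\qquad \eta(\mathfrak s)=|\Pi^{\tau_0}|\,\eta^\circ(L,\tau_0).$$
In each degree the $\epsilon_i$ are the eigenvalues of a rational matrix of finite order. So $\eta^\circ$ is a nonzero integer, unchanged when $\tau_0$ is replaced by $\tau_0^{-1}$.

**Proposition 2.3.** *Under (H3), $\pm m(\mathfrak s)\eta(\mathfrak s)$ is a power of $q^{1/2}$.*

The use of nilpotent orbits to sum spectral contributions follows an idea of Kazhdan and Okounkov [KO].

*Proof.* We may take $\tau_0$ of finite order.

*Step 1: reduction to $L$.* A bounded parameter lying over $\mathfrak s$ is given by an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\mathfrak l$ and a bounded element $\tau\in L\tau_0$ centralizing it. These data are taken up to conjugation by a group containing $L$ with index $|\Pi^{\tau_0}|$. By the orbit–stabilizer formula, we may use $L$-conjugacy classes and centralizers in $L$ in (2.1), provided we divide by this index.

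*Step 2: an integral for each orbit.* Fix a $\tau_0$-stable nilpotent orbit $O$ and a triple with $e\in O$. Decompose $\mathfrak l^e=\bigoplus_{j\ge0}\mathfrak l^e_j$ under $h$, and put $P_j(x)=\det(1-x\tau\mid\mathfrak l_j^e)$. Each $\mathfrak l^e_j$ is a self-dual unitary representation of $\tau$, so $P_j(x)>0$ for $0\le x<1$.

The conductor of $\mathrm{Ad}\circ\xi$ is that of $\mathrm{Ad}\circ\phi$ plus $\dim O$. Hence
$$|\gamma^*(0,\mathrm{Ad}\circ\xi)|=c\,q^{\dim O/2}\,\mathrm{Jac}(\tau)\,\frac{\prod_{j>0}P_j(q^{-j/2})}{\prod_{j\ge0}P_j(q^{-1-j/2})}.$$
Here $c$ is a power of $q^{1/2}$ depending only on $\mathfrak s$, and $\mathrm{Jac}(\tau)=|\det(1-\tau\mid \mathfrak l_0^e/(\mathfrak l^e_0)^\tau)|$.

Let $K$ be a maximal compact subgroup of $Z_L(e,h,f)$. Up to conjugacy, $\tau$ ranges over a compact coset $K\tau_e$. For almost all $\tau$, the map
$$K/K^\tau\times (K^\tau)^\circ\to K\tau_e,\qquad (k,a)\mapsto ka\tau k^{-1},$$
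is an open embedding near $a=1$, with Jacobian $\mathrm{Jac}(\tau)$ at $a=1$. So the invariant probability measure on $K\tau_e$ pushes forward to $\mathrm{Jac}(\tau)\,d\xi/|\pi_0Z_L(\xi)|$. Therefore
$$m(\mathfrak s)=\frac{c}{|\Pi^{\tau_0}|}\sum_{O}q^{\dim O/2}I_O(q^{-1/2}),\qquad I_O(x)=\int_{K\tau_e}\frac{\prod_{j>0}P_j(x^j)}{\prod_{j\ge0}P_j(x^{j+2})}\,d\tau. \tag{2.2}$$

*Step 3: summing over orbits.* Let $\mathbb G_m$ act on $\mathfrak l$ with weight $2$. For a $\tau_0$-stable locally closed union $Y$ of nilpotent orbits, set
$$\chi(Y)=\sum_{i,n}(-1)^i\operatorname{tr}\big(\tau_0\mid H^i_Y(\mathfrak l,\mathcal O)^L_n\big)\,x^n,$$
where $n$ denotes the $\mathbb G_m$-weight.

Take $Y=O$. The only nonzero local cohomology sheaf is in degree $\operatorname{codim}O$. It has a filtration with graded pieces $\operatorname{Sym}^k\mathcal V\otimes\det\mathcal V$, where $\mathcal V$ is the normal bundle. For an equivariant bundle on $O$ with fibre $V$ at $e$, the $L$-invariant cohomology is $H^*(\mathfrak u,V)^K$, where $\mathfrak u=\bigoplus_{j>0}\mathfrak l_j^e$.

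The element $(h(x)^{-1},x)\in L\times\mathbb G_m$ fixes $e$. It acts by $x^j$ on $(\mathfrak l^e_j)^*\subset\mathfrak u^*$, and by $x^{j+2}$ on the corresponding summand of $\mathcal V_e\cong\mathfrak l^f$. All these weights are positive, so every weight space is finite-dimensional. The total weight of $\det\mathcal V_e$ is $2\dim\mathfrak l-\dim O$.

Since $\tau$ preserves the symplectic form on $T_eO$, it acts on $\det\mathcal V_e$ by $\det(\tau_0\mid\mathfrak l)=\pm1$. Also $\dim O$ is even. The Chevalley–Eilenberg complex therefore gives
$$\chi(O)=\pm x^{2\dim\mathfrak l-\dim O}I_O(x),$$
with a sign independent of $O$.

Filter the nilpotent cone $\mathcal N$ by orbit dimension. Orbits moved by $\tau_0$ contribute trace zero, so $\chi(\mathcal N)=\sum_O\chi(O)$. On the other hand $H^*_{\mathcal N}(\mathfrak l,\mathcal O)^L=H^*_{\{0\}}(\mathfrak l/\!/L,\mathcal O)$, which gives
$$\chi(\mathcal N)=\pm\prod_i\frac{x^{2d_i}}{1-\epsilon_ix^{2d_i}}.$$
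All these series converge for $|x|<1$. Putting $x=q^{-1/2}$ and using (2.2), we obtain $m(\mathfrak s)=\pm c\,q^{\dim\mathfrak l}/\eta(\mathfrak s)$. ∎

## 3. Integral functions on tame parameters

### 3.1. Tame data

A *tame datum* consists of a split connected reductive $\Lambda$-group $H$, a Borel pair $(B,T)$, and an action on $(H,B,T)$ of a finite group $\Xi=\langle\theta,\varphi\rangle$ with $\varphi\theta\varphi^{-1}=\theta^q$. Working in $H\rtimes\Xi$, put
$$X_H=\{(\sigma,\tau)\in H\theta\times H\varphi:\ \tau\sigma\tau^{-1}=\sigma^q\},\qquad A_H=\mathcal O(X_H)^H.$$
The scheme $X_H$ is flat and reduced [DHKM1, §2], and $\sigma$ is semisimple on its closed complex orbits. So an element of $A_{H,\mathbb C}=A_H\otimes\mathbb C$ is determined by its values at complex points with $\sigma$ semisimple.

Let $\Delta$ be the set of simple roots and $W$ the Weyl group. Call the datum *special* if $X^*(T)$ has a $\Xi$-stable basis $(\omega_i)_{i\in I}$, with $I\supset\Delta$, such that $\langle\omega_i,\alpha^\vee\rangle=\delta_{i\alpha}$ for $\alpha\in\Delta$. Every $\Xi$-stable standard Levi subgroup of a special datum is special. **In the rest of §3, $H$ is special.**

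The group $S=T^\theta$ is then a torus. Its character group is the group of coinvariants $X^*(T)_\theta$, which we embed in $X^*(T)_{\mathbb Q}$ by averaging over $\theta$. Fix a $W\rtimes\Xi$-invariant inner product on $X^*(T)_{\mathbb Q}$.

We use the following standard facts on twisted conjugacy [St2]. We have $Z_H(S)=T$. The semisimple classes in $H\theta(\mathbb C)$ are the closed ones, and each meets $T\theta$. For $\sigma\in T\theta$, the group $L=Z_H(\sigma)^\circ$ is reductive, with Borel pair $(B\cap L,S)$.

In fact **$Z_H(\sigma)$ is connected**. The derived group $H_{\rm der}$ is simply connected, so $H_{\rm der}^\sigma$ is connected [St2, Thm 8.1]. Moreover $(H/H_{\rm der})^\theta$ is a torus, and $L$ surjects onto it.

Put $\mathfrak c_H=\operatorname{Spec}\mathcal O(H\theta)^H$. The map $\Phi(\sigma)=\varphi^{-1}\sigma^q\varphi$ preserves $H\theta$ and descends to $\mathfrak c_H$. Let $C_H$ be the coordinate ring of the fixed scheme $\mathfrak c_H^\Phi$. The map $(\sigma,\tau)\mapsto[\sigma]$ gives a homomorphism $C_H\to A_H$.

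**Lemma 3.1.** *The algebra $C_H$ is finite free over $\Lambda$, and $C_{H,\mathbb C}$ is reduced. Each $y\in\mathfrak c_H^\Phi(\mathbb C)$ comes from some $(\sigma,\tau)\in X_H(\mathbb C)$ with $\sigma$ semisimple. Put $J(y)=\eta^\circ(Z_H(\sigma),\tau)$, and*
$$\operatorname{res}(b)=\sum_y\frac{b(y)}{J(y)}\qquad(b\in C_{H,\mathbb C}).$$
*Then $C_H=\{b\in C_{H,\mathbb C}:\operatorname{res}(bC_H)\subset\Lambda\}$.*

*Proof.* For a $\theta$-orbit $o\subset I$, let $\chi_o\in\mathcal O(H\theta)^H$ be the twisted character of the Weyl module of highest weight $\sum_{i\in o}\omega_i$. Its restriction to $T\theta$ is that weight plus lower terms. Induction on highest weights gives
$$\mathcal O(\mathfrak c_H)=\mathcal O(T\theta/T)^{W^\theta}=\Lambda\big[\chi_o\ (o\subset\Delta),\ \chi_o^{\pm1}\ (o\not\subset\Delta)\big].$$

The preimage of $\mathfrak c_H^\Phi$ in the torus $T\theta/T\cong T_\theta$ is, as a set, the union of the loci $\Phi(t)=w(t)$ for $w\in W^\theta$. Each locus is finite over $\Lambda$, because $q\varphi^{-1}-w$ is an isogeny. So $C_H$ is finite. It is cut out in the smooth scheme $\mathfrak c_H$ by as many equations as the relative dimension, so it is a flat complete intersection.

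If $y=[\sigma]$ is fixed and $\sigma$ is semisimple, then $\Phi(\sigma)$ is conjugate to $\sigma$. This provides $\tau$. Put $L=Z_H(\sigma)$. By Luna's slice theorem, $l\mapsto l\sigma$ induces a map $L/\!/L\to\mathfrak c_{H,\mathbb C}$ that is étale at $1$. It intertwines $l\mapsto\tau^{-1}l^q\tau$ with $\Phi$. In exponential coordinates we find $\det(1-d\Phi_y)=J(y)\ne0$.

The last assertion is now Tate's theorem [MR, Appendix]: for a finite flat, generically étale complete intersection, the dual lattice under the trace form is generated by the inverse of the Jacobian. ∎

### 3.2. The functions $e_\lambda(b)$

Let $\mathcal D$ be the set of dominant $\varphi$-fixed elements of $X^*(S)$. For $\lambda\in\mathcal D$, let $M=M_\lambda$ be the standard Levi subgroup whose roots are those orthogonal to $\lambda$. Let $P$ be the parabolic with Levi $M$ that contains the Borel subgroup opposite to $B$. Both are $\Xi$-stable. Consider the conjugation quotient stacks
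$$[M\theta/M]\longleftarrow[P\theta/P]\xrightarrow{\ \pi\ }[H\theta/H].$$
The map $\Phi$ acts compatibly on all three, acting on the groups by $\varphi^{-1}$. The map $\pi$ is projective, and its fibre over $\sigma$ is $(H/P)^\sigma$.

The lattice $X^*(M)$ is spanned by a $\Xi$-stable subset of the basis $(\omega_i)$. Hence $\lambda$ lifts to some $\tilde\lambda\in X^*(M)$, and
$$\tilde\lambda\circ\varphi^{-1}-\tilde\lambda=\nu-\nu\circ\theta\qquad\text{for some }\nu\in X^*(M).$$
Let $\mathcal L$ be the line bundle on $[M\theta/M]$ defined by $\tilde\lambda$. The invertible function $m\theta\mapsto\nu(m)$ transforms under conjugation by $\nu-\nu\circ\theta$. It therefore gives an isomorphism $\Phi^*\mathcal L\cong\mathcal L$.

A point $(\sigma,\tau)$ of $X_H$ gives an isomorphism $\varphi^{-1}\tau:\sigma\to\Phi(\sigma)$ in $[H\theta/H]$. So if $\mathcal K$ is a perfect complex on $[H\theta/H]$, any map $\Phi^*\mathcal K\to\mathcal K$ pulls back to an endomorphism of a perfect complex on $X_H$. Its trace lies in $A_H$.

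Applied to $M$ and $\mathcal L$, this construction gives a unit $u_\lambda\in A_M^\times$. Now pull $\mathcal L$ back to $[P\theta/P]$ and put $\mathcal K=R\pi_*\mathcal L$. This complex is perfect, since $\pi$ is a projective map of smooth stacks. For $b\in\mathcal O(\mathfrak c_M)$, define
$$e_\lambda(b)=\operatorname{tr}\big(\Phi^*\mathcal K\to R\pi_*\Phi^*\mathcal L\cong\mathcal K\xrightarrow{\ b\ }\mathcal K\big)\in A_H.$$

Finally we define leading terms. Choose $d>0$ such that $d(\,\cdot\,,\lambda)$ is a cocharacter $\lambda^\vee$ of $T$. It is $\Xi$-fixed and has centralizer $M$. For $f\in A_{H,\mathbb C}$, let $\mathrm{lt}_\lambda(f)\in A_{M,\mathbb C}$ be the coefficient of $a^{d|\lambda|^2}$ in the Laurent polynomial
$$a\mapsto f(\sigma,\lambda^\vee(a)\tau),\qquad(\sigma,\tau)\in X_M.$$

**Proposition 3.2.**

1. *The function $e_\lambda(b)$ depends only on the image of $b$ in $C_{M_\lambda}$, and the maps $e_\lambda$ induce a linear isomorphism*
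$$\bigoplus_{\lambda\in\mathcal D}C_{M_\lambda,\mathbb C}\xrightarrow{\ \sim\ }A_{H,\mathbb C}.$$
2. *The subring $C_{H,\mathbb C}\subset A_{H,\mathbb C}$ consists of all the locally constant functions.*
3. *If $|\lambda'|\le|\lambda|$, then $\mathrm{lt}_\lambda(e_{\lambda'}(b))$ equals $u_\lambda b$ when $\lambda'=\lambda$, and $0$ otherwise.*

*Proof.* Let $\sigma\in T\theta(\mathbb C)$ have $\Phi$-fixed class, and put $L=Z_H(\sigma)$. The elements $\tau$ with $(\sigma,\tau)\in X_H$ normalize $L$ and form a single coset $L\tau_0$. Choose $\tau_0$ normalizing $(B\cap L,S)$. It acts on $S$ through an element of $W^\theta\varphi$.

By the Peter–Weyl theorem, $\mathcal O(L\tau_0)^L$ has a basis consisting of the twisted characters $\chi_\mu$ of the irreducible representations $V_\mu$. Here $\mu$ runs over the $\tau_0$-fixed $L$-dominant weights.

*Step 1: the fibre $Y=(H/P)^\sigma$.* This scheme is smooth, and its tangent space at $gP$ is $\mathfrak l/(\mathfrak l\cap{}^g\mathfrak p)$. So its components are projective $L$-orbits. Its $S$-fixed points are the $wP$ with $w\in W^\theta/W_M^\theta$, and $S$ acts on the fibre of $\mathcal L$ at $wP$ by $w\lambda$.

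The components are therefore indexed by the $L$-dominant weights $\mu\in W^\theta\lambda$. The component $Y_\mu$ is the quotient of $L$ by the parabolic whose roots $\alpha$ satisfy $(\alpha,\mu)\le0$. Also $\tau_0Y_\mu=Y_{\tau_0\mu}$.

The map $Y\to\mathfrak c_M$, $gP\mapsto[g^{-1}\sigma g]$, takes a constant value $y_\mu$ on $Y_\mu$. A semisimple element of $P\theta$ is $P$-conjugate to its projection to $M\theta$. Hence $\mu\mapsto y_\mu$ is a bijection onto the fibre of $\mathfrak c_M(\mathbb C)\to\mathfrak c_H(\mathbb C)$ over $[\sigma]$. It intertwines $\tau_0^{-1}$ with $\Phi$, because $g'=\tau_0^{-1}g\varphi$ satisfies $g'^{-1}\sigma g'=\Phi(g^{-1}\sigma g)$.

The dominant $W^\theta$-conjugate of any $\tau_0$-fixed weight lies in $\mathcal D$. Choosing one $\sigma$ in each $\Phi$-fixed semisimple class, we thus get a bijection
$$\{(\sigma,\mu):\mu\text{ is $L$-dominant and $\tau_0$-fixed}\}\ \longleftrightarrow\ \{(\lambda,y):\lambda\in\mathcal D,\ y\in\mathfrak c_{M_\lambda}^\Phi(\mathbb C)\}, \tag{3.1}$$
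under which $|\mu|=|\lambda|$.

*Step 2: the derived fibre.* The cokernel of $d\pi$ at $gP$ is
$$\mathfrak h/\big((1-\mathrm{Ad}\,\sigma)\mathfrak h+{}^g\mathfrak p\big)=\mathfrak l/(\mathfrak l\cap{}^g\mathfrak p).$$
So the excess bundle is the tangent bundle of $Y$. Since $Y$ is smooth, the Koszul complex shows that the Tor sheaves of the derived fibre of $\pi$ are the $\Omega^i_Y$. Thus $e_\lambda(b)(\sigma,\tau)$ is an alternating sum of traces on the groups $H^j(Y_\mu,\Omega^i\otimes\mathcal L)$. Only the $\tau_0$-stable components contribute, and $b$ acts on $Y_\mu$ by the scalar $b(y_\mu)$.

The weights of the fibre of $\Omega^i\otimes\mathcal L$ are $\mu-\beta$, where $\beta$ is a sum of $i$ distinct roots $\alpha$ of $L$ with $(\alpha,\mu)>0$. Let $\rho$ be the half-sum of the positive roots of $L$. By Bott's theorem, every $V_\nu$ occurring in the cohomology satisfies
$$\nu=w\mu+\big(w(\rho-\beta)-\rho\big)$$
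for some such $\beta$ and some $w$ in the Weyl group of $L$.

Now $w\mu\le\mu$. Also $w(\rho-\beta)\le\rho$, because $\rho-\beta$ is a weight of the irreducible representation of highest weight $\rho$. So $\nu\le\mu$. Equality forces $w\mu=\mu$ and $\beta=\rho-w^{-1}\rho$. Then $(\beta,\mu)=0$, so $i=0$. For $i=0$ the cohomology is $V_\mu$, in degree zero. We conclude that
$$e_\lambda(b)|_{L\tau_0}=\sum_{\mu}b(y_\mu)\Big(c_\mu\chi_\mu+\sum_{|\nu|<|\mu|}c_{\mu\nu}\chi_\nu\Big),\qquad c_\mu\ne0, \tag{3.2}$$
where $\mu$ runs over the $\tau_0$-fixed $L$-dominant elements of $W^\theta\lambda$.

*Step 3: parts 1 and 2.* Formula (3.2) involves only the values of $b$ on $\mathfrak c_M^\Phi$. By (3.1) and (3.2), the composite
$$\bigoplus_\lambda C_{M_\lambda,\mathbb C}\to A_{H,\mathbb C}\hookrightarrow\prod_{[\sigma]}\mathcal O(L\tau_0)^L$$
is triangular with nonzero diagonal entries. Only finitely many basis vectors have norm below a given bound, so both arrows are bijective. This proves part 1. Each factor on the right is a domain, which proves part 2.

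*Step 4: part 3.* Evaluate at a point $(\sigma,\tau)\in X_M(\mathbb C)$ with $\sigma\in T\theta$. All weights occurring in the derived fibre for $\lambda'$ have norm at most $|\lambda|$. By the Cauchy–Schwarz inequality, only the weight $\lambda$ can contribute to $\mathrm{lt}_\lambda$.

This weight occurs only if $\lambda'=\lambda$, and then only as the highest weight line of $H^0(Y_\lambda,\mathcal L)$. That line maps isomorphically to the fibre of $\mathcal L$ at the base point of $H/P$. There our endomorphism acts by $u_\lambda(\sigma,\tau)\,b(\sigma)$. ∎

## 4. Proof of Theorem 2

### 4.1. Charts

Let $\phi_0:W_F\to{}^LG(\Lambda)$ be a parameter with finite image that normalizes a Borel pair of $H=Z_{\hat G}(\phi_0(P_F))^\circ$, where $P_F$ is wild inertia. Conjugation by $\phi_0$ makes $H$ a tame datum. Multiplying $\phi_0$ by tame cocycles embeds $X_H$ in $\mathrm{Par}_G$. Let $\tilde H$ be the stabilizer of $X_H$ in $Z_{\hat G}(\phi_0(P_F))$.

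By [DHKM1, §§1, 3], $\hat G\times^{\tilde H}X_H$ is open and closed in $\mathrm{Par}_G$, and $\mathrm{Par}_G$ is a disjoint union of such subschemes. We call them *charts*. The corresponding factor of $R_G$ is $A_H^{\tilde H/H}$.

**Lemma 4.1.** *The group $\pi_0Z_{\hat G}(\phi_0(P_F))$ is a $p$-group.*

*Proof.* By induction along a composition series of $\phi_0(P_F)$, it suffices to treat the fixed points of an automorphism $g$ of order $p$ of a connected complex reductive group $K$. The universal cover of $K$ is the product of a simply connected semisimple group and a vector space. Its $g$-fixed subgroup is connected by [St2, Thm 8.1]. So $\pi_0(K^g)$ embeds in $H^1(\langle g\rangle,\pi_1K)$, which is killed by $p$. ∎

Every tame datum $H$ has a *special cover*: an equivariant surjection $H'\to H$ from a special datum, whose kernel $Z$ is a central torus. To construct one, take a saturated equivariant embedding $j$ of $X^*(T)$ in a permutation lattice $P_0$, for example the coinduced lattice. Embed $X^*(T)$ in $P_0\oplus\mathbb Z^\Delta$ by
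$$x\mapsto\big(j(x),(\langle x,\alpha^\vee\rangle)_{\alpha\in\Delta}\big).$$
Take the images of the simple roots as simple roots, and the coordinates on $\mathbb Z^\Delta$ as simple coroots. This defines $H'$. The action of $\Xi$ is a pinned action twisted by a cocycle in $T_{\rm ad}$, so it lifts to $H'$.

**Lemma 4.2.** *Fix a chart and a special cover $H'$. There is an $\mathcal O(Q_G)$-linear map $\mathrm{Av}:A_{H',\mathbb C}\to\mathcal O(Q_G)$ with the following properties.*

1. *$\mathrm{Av}(A_{H'})\subset R_G$.*
2. *If $y\in\mathfrak c_{H'}^\Phi(\mathbb C)$ lies over the component $\mathfrak s$ of $Q_G$, then*
$$\mathrm{Av}(1_y)\in\pm p^{\mathbb Z}\,\frac{\eta(\mathfrak s)}{J(y)}\,1_{\mathfrak s}.$$

*Proof.* The lifts of a point $(\sigma,\tau)\in X_H$ to $H'\theta\times H'\varphi$ form a $Z^2$-torsor. Changing the lift changes the defect $\tau'\sigma'\tau'^{-1}\sigma'^{-q}\in Z$ through a homomorphism $Z^2\to Z$. This homomorphism is faithfully flat, because its image contains $(1-\theta)Z$ and $\varphi-q$ is an isogeny of $Z_\theta$. Let $D$ be its kernel. Then $X_{H'}\to X_H$ is a torsor under the diagonalizable group $D$, and $A_H=A_{H'}^D$.

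Define $\mathrm{Av}$ by projecting to the $D$-invariants, averaging over $\tilde H/H$, and extending by zero. The projection is defined over $\Lambda$ because $D$ is diagonalizable. The average is defined over $\Lambda$ by Lemma 4.1. This proves part 1. By Proposition 3.2(2),
$$\mathrm{Av}(1_y)\in p^{\mathbb Z}\,n_y^{-1}1_{\mathfrak s},$$
where $n_y$ is the size of the $D(\mathbb C)$-orbit of $y$.

It remains to compute $n_y$. The group $D(\mathbb C)$ acts on $\mathfrak c_{H'}^\Phi(\mathbb C)$ through a surjection onto the finite group $Z_\theta^\Phi=\ker(q\varphi^{-1}-1\mid Z_\theta(\mathbb C))$. Represent $y$ by $(\sigma',\tau')$ with $\sigma'$ semisimple, and let $(\sigma,\tau)$ be its image in $X_H$. Consider the homomorphism
$$\delta:Z_H(\sigma)\to Z_\theta(\mathbb C),\qquad g\mapsto g'\sigma'g'^{-1}\sigma'^{-1},$$
where $g'$ is any lift of $g$. Its image is the stabilizer of $y$. Its kernel is the image of the connected group $Z_{H'}(\sigma')$, which is $L=Z_H(\sigma)^\circ$. Moreover $\delta(\tau^{-1}g\tau)=\Phi\delta(g)$. Therefore
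$$n_y=|Z_\theta^\Phi|\,/\,|\pi_0(Z_H(\sigma))^\tau|.$$
On the other hand,
$$J(y)=\eta^\circ(L,\tau)\det(1-q\varphi^{-1}\mid\operatorname{Lie}Z_\theta)=\pm\eta^\circ(L,\tau)\,|Z_\theta^\Phi|.$$
By Lemma 4.1, $\pi_0Z_H(\sigma)$ is a normal subgroup of $p$-power index in the group $\Pi$ of §2.3. So $J(y)/n_y\in\pm p^{\mathbb Z}\eta(\mathfrak s)$. ∎

### 4.2. The proof

Assume (H1)–(H3), and regard $E_G$ as a subring of $\mathcal O(Q_G)$ containing $R_G$. Fix a chart and a special cover $H'$. Let $\mathcal E_{H'}\subset A_{H',\mathbb C}$ be the $A_{H'}$-submodule generated by the pullback of $E_G$. It contains $A_{H'}$.

**Step 1: $\mathcal E_{H'}\cap C_{H',\mathbb C}=C_{H'}$.**

By Lemma 4.2(1) and (H2), we have $\mathrm{Av}(\mathcal E_{H'})\subset E_G$. Write $\mathrm{Av}(1_y)=a_y1_{\mathfrak s_y}$, and define $v\in C_{H',\mathbb C}$ by
$$v(y)=J(y)\,a_y\,m(\mathfrak s_y).$$
By Lemma 4.2(2) and Proposition 2.3, every value $v(y)$ is a unit of $\Lambda$. Applying Lemma 2.2 to $\mathrm{Av}(b)$ gives
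$$\operatorname{res}(vb)\in\Lambda\qquad\text{for all }b\in\mathcal E_{H'}\cap C_{H',\mathbb C}.$$
This intersection is a $C_{H'}$-module, so Lemma 3.1 gives $vb\in C_{H'}$ for all such $b$.

Taking $b=1$ shows that $v\in C_{H'}$. The norm of $v$ is a unit, so $v$ is invertible in $C_{H'}$. Hence every such $b$ lies in $C_{H'}$.

The same argument applies to any chart of any standard Levi subgroup of $G$, with any special cover.

**Step 2: $\mathcal E_{H'}=A_{H'}$.**

Let $z\in\mathcal E_{H'}$. By Proposition 3.2(1), write $z=\sum e_\lambda(b_\lambda)$ with $b_\lambda\in C_{M_\lambda,\mathbb C}$. The terms with $b_\lambda\in C_{M_\lambda}$ lie in $A_{H'}$, and we subtract them. Suppose that some term remains, and choose one with $|\lambda|$ maximal.

The image of $\lambda^\vee$ in $\hat G$ commutes with $\phi_0(W_F)$. After conjugating by $\hat G(\Lambda)$, it is a dominant cocharacter of the standard torus. It is then Galois-fixed, since its conjugacy class is. So its centralizer in ${}^LG$ is ${}^LM$ for a standard Levi subgroup $M$ of $G$. The parameter $\phi_0$ defines a chart for $M$ with tame datum $Z_H(\lambda^\vee)$, and $M_\lambda\subset H'$ is a special cover of that datum.

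By Lemma 2.1 and (H1), the restriction of $z$ to $X_{M_\lambda}$ lies in the module $\mathcal E_{M_\lambda}$ generated by $E_M$. For the same reason, this module is stable under the substitutions $\tau\mapsto\lambda^\vee(a)\tau$ with $a\in\Lambda^\times$. The residue field of $\Lambda$ is infinite, so a Vandermonde argument shows that the module contains every homogeneous component of each of its elements. By Proposition 3.2(3),
$$u_\lambda b_\lambda=\mathrm{lt}_\lambda(z)\in\mathcal E_{M_\lambda}.$$
Since $u_\lambda$ is a unit of $A_{M_\lambda}$, Step 1 gives $b_\lambda\in C_{M_\lambda}$. This contradicts the choice of $\lambda$.

**Conclusion.** On each chart, an element of $E_G$ pulls back to an element of $A_{H'}$. It is invariant under $D$ and $\tilde H$, so it lies in $A_H^{\tilde H/H}$. Hence $E_G\subset R_G$. ∎

## 5. Classical groups

An element of the complex Bernstein centre lies in $\mathfrak Z_G$ exactly when it preserves $C_c^\infty(G,\Lambda)$. We use this criterion twice.

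### 5.1. The Fargues–Scholze map

The Fargues–Scholze correspondence is compatible with twists, products, parabolic induction, and homomorphisms that induce an isomorphism of adjoint groups [FS, Thm I.9.6].

**Lemma 5.1.** *Let $G$ be any quasi-split group.*

1. *For every $\ell\neq p$, the Fargues–Scholze map sends $R_G$ into $\mathfrak Z_G$.*
2. *Suppose that, for each standard Levi subgroup, the correspondence restricts to a bijection from $\psi$-generic supercuspidal representations to elliptic parameters. Then it satisfies (H1).*

*Proof.* (1) Embed $G$ in a group $G_1$ with connected centre and the same derived group. Then $\pi_1(\hat G_1)$ is torsion-free, so $R_{G_1}$ maps to $\mathfrak Z_{G_1}$ by [FS].

An element $f\in R_G$ gives a complex central element $z$ for $G$, and its pullback to $R_{G_1}$ gives $z_1\in\mathfrak Z_{G_1}$. These act in the same way on every irreducible representation of $G_1$, and hence on $C_c^\infty(G_1,\mathbb C)$. So $z$ preserves $C_c^\infty(G_1,\Lambda)$, and therefore its quotient $C_c^\infty(G,\Lambda)$.

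(2) Points of $\Omega_G$ are represented by pairs $(M,\pi)$ with $M$ standard and $\pi$ generic supercuspidal. Points of $Q_G$ are represented by pairs $(M,\phi)$ with $\phi$ elliptic. On both sides, two pairs are equivalent exactly when they are related by a relative Weyl group element that matches the simple roots of the two Levi subgroups. Such elements have representatives compatible with $\psi$ [Sh, §3].

So $\Omega_G\to Q_G$ is bijective. It matches components, because these come from orbits of unramified twists. As $Q_G$ is normal, it is an isomorphism. The same argument applies to each Levi subgroup. ∎

### 5.2. Checking the hypotheses

A Levi subgroup of a classical group is a product of general linear groups and a classical group of the same type. The hypotheses pass to products. For general linear groups they hold by [FS] and [HII].

**(H1).** For unitary, symplectic and odd orthogonal groups this is proved in [DHKM2].

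For $SO_{2n}$, let $\varepsilon$ be the outer involution fixing $(U,\psi)$. Arthur's correspondence gives a bijection between $\varepsilon$-orbits of generic supercuspidal representations and $\varepsilon$-orbits of elliptic parameters [Ar, At, Xu]. Corresponding orbits have the same size [Ar, AG2]. The Fargues–Scholze correspondence is $\varepsilon$-equivariant, and it induces this bijection on orbits [DHKZ, Thm II]. It is therefore itself bijective on these sets, and Lemma 5.1(2) applies.

**(H3).** Each tempered packet contains a unique $\psi$-generic member [Ar, Mok, At]. The Plancherel density (2.1) is established:

- in [BP1] for unitary groups;
- in [BP2, Thm 1.1] for symplectic and even orthogonal groups;
- for odd orthogonal groups, by the formal degree formula of [ILM] together with the normalization of intertwining operators [Sh, Ar], as explained in [BP2, §1.3].

For $SO_{2n}$ these results identify the two measures modulo $\varepsilon$. Both measures are $\varepsilon$-invariant, so they are equal.

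**(H2).** For unitary and special orthogonal groups, [DHKZ, Thm II] and Lemma 5.1(1) give the map $R_G\to\mathfrak Z_G$.

The symplectic groups are not covered by [DHKZ]. We obtain their map $R_G\to\mathfrak Z_G$ from the orthogonal case by the theta correspondence. The idea of comparing integral Bernstein centres through the Weil representation appears in [MT].

### 5.3. Symplectic groups

Let $G=Sp_{2n}$, and let $G^+$ be the split group $SO_{2N}$ with $N\ge2n+2$. Define $\iota:Q_G\to Q_{G^+}$ by
$$\iota(\phi)=\phi\oplus\bigoplus_{|j|\le N-n-1}|\cdot|^j.$$
We will show that all integral functions for $G$ come from $G^+$. The case $\ell=2$ requires the following lemma.

**Lemma 5.2.** *Let $q$ be odd, and let $H=SO(V)$ with $\dim V=2m+1$ and $\Xi$ trivial. Define $\zeta\in A_H$ by*
$$\zeta=\tilde\tau\tilde\sigma\tilde\tau^{-1}\tilde\sigma^{-q}\in\mu_2,$$
*using any fppf-local lifts to $Spin(V)$. Then $A_H$ is generated by $\zeta$ and by the coefficients of the characteristic polynomials on $V$ of $\Lambda$-linear combinations of words in $\sigma,\tau$.*

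*Proof.* Use the special cover $H'=GSpin(V)$, with similitude character $\nu$. Here $Z=\mathbb G_m$, $D=\mu_{q-1}\times\mathbb G_m$, and $\zeta=\nu(\sigma)^{(q-1)/2}$.

*Step 1.* We claim that every standard Levi subgroup $M'\subset H'$ satisfies
$$A_{M'}\cap C_{M',\mathbb C}=C_{M'}. \tag{5.1}$$
The derived group of $M'$ is simply connected. By [St1], the regular locus $M'_{\rm reg}$ is smooth and surjective over $\mathfrak c=\mathfrak c_{M'}$, and each geometric fibre is a single conjugacy class. The action map
$$M'\times M'_{\rm reg}\to M'_{\rm reg}\times_{\mathfrak c}M'_{\rm reg}$$
is then a surjection of smooth schemes with equidimensional fibres. So it is faithfully flat.

Suppose $\sigma$ is regular and lies over $\mathfrak c^\Phi$. Its semisimple part is conjugate to its own $q$-th power. Its unipotent part generates the same closed subgroup as its $q$-th power. Hence $\sigma^q$ is regular. Pulling back the action map along $\sigma\mapsto(\sigma,\sigma^q)$, we see that the open subscheme of $X_{M'}$ where $\sigma$ is regular is faithfully flat over $C_{M'}$. This proves (5.1).

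*Step 2.* Let $f=\sum e_\lambda(b_\lambda)\in A_H$, and choose $\lambda$ of maximal norm with $b_\lambda\ne0$. We may take $u_\lambda=\lambda(\tau)$. The function $\mathrm{lt}_\lambda(f)=\lambda(\tau)b_\lambda$ is integral and $D$-invariant. Hence $\lambda$ is a weight of $H$, say
$$\lambda=\sum_kn_k(x_1+\dots+x_k),\qquad n_k\ge0,$$
in standard coordinates. By (5.1), $b_\lambda$ lies in $C_{M_\lambda}^{\mu_{q-1}}$.

Put $M=M_\lambda/Z$. The ring $\mathcal O(\mathfrak c_{M_\lambda})$ is graded by the action of $Z$, and $\nu$ is a unit of degree $2$. So $C_{M_\lambda}^{\mu_{q-1}}$ is generated by $\zeta$ and the image of $\mathcal O(M)^M$. The group $M$ is a product of general linear groups and an odd special orthogonal group. Thus $\mathcal O(M)^M$ is generated by the coefficients of the characteristic polynomials of the blocks and by the inverse determinants.

*Step 3.* Let $g_0$ be a polynomial in $\zeta$ and the coefficients of the characteristic polynomial of $\sigma$ on $V$. Let $p_k\in\Lambda[t]$, and put
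$$g=g_0\prod_{n_k>0}\operatorname{tr}(\wedge^k\tau)^{n_k-1}\operatorname{tr}\big(\wedge^k(\tau\,p_k(\sigma))\big).$$
This lies in the subalgebra described in the lemma. On each coset $L\tau_0$ it is a matrix coefficient of $\bigotimes(\wedge^kV)^{\otimes n_k}$. By (3.2), its expansion therefore involves only $\lambda$ and weights of smaller norm. Writing $V_k$ for the span of the $k$ highest weight lines of $V$, we have
$$\mathrm{lt}_\lambda(g)=\lambda(\tau)\,g_0\prod_{n_k>0}\det\big(p_k(\sigma)\mid V_k\big).$$

The $\Lambda$-span of the functions $\mathrm{lt}_\lambda(g)/\lambda(\tau)$ is a subalgebra of $C_{M_\lambda}$. It contains $\zeta$ and the coefficients of the characteristic polynomials of $\sigma$ on $V$ and on these $V_k$. It contains the inverse determinants, because $C_{M_\lambda}$ is finite over $\Lambda$. Dividing monic polynomials, we find that it contains the coefficients for every block of $M$.

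By Step 2 it contains $b_\lambda$. Subtracting a linear combination of such functions $g$ from $f$ removes the term indexed by $\lambda$ and changes only terms of smaller norm. Induction completes the proof. ∎

**Lemma 5.3.** *On any finite union of charts, each element of $R_G$ equals $\iota^*f^+$ for some $O_{2N}$-invariant $f^+\in R_{G^+}$.*

*Proof.* Suppose first that $\ell$ is odd. By [FS, Thm VIII.3.6], the ring in question is generated by functions $h(\phi(w_1),\dots,\phi(w_r))$ with $h\in\mathcal O(SO_{2n+1}^r)^{SO_{2n+1}}$. When $2$ is invertible, these invariant rings are generated by the coefficients of characteristic polynomials of words [Zu, Qu]. The characteristic polynomial of $\phi(w)$ is that of $\iota(\phi)(w)$ divided by a fixed monic polynomial over $\Lambda$. The claim follows.

Now let $\ell=2$, so that $p$ is odd. On a chart, split the standard representation as $V_w\oplus V_t$, where $V_t$ is the space of $P_F$-invariants. A group of odd order has no nontrivial self-dual irreducible representation. So $\dim V_t$ is odd, and the centralizer of wild inertia is $H_w\times SO(V_t)$, where $H_w$ is a product of general linear groups. In particular the chart is determined by the representation of $P_F$, and $\iota$ sends distinct charts to distinct charts.

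The Weil group acts on $V_t$ by a fixed character $\chi$ with $\chi^2=1$, times a tame parameter for $SO(V_t)$. So the ring of the chart is $A_{H_w}\otimes A_{SO(V_t)}$.

The corresponding chart for $G^+$ comes from $X_{H_w}\times X^+$. Here $X^+$ consists of the tame parameters, with prescribed image in the component group, into an even orthogonal group $O(V_t^+)$. Thus $A_{H_w}$ lies in the image of the $O_{2N}$-invariant elements of $R_{G^+}$. So do the coefficients of the characteristic polynomials on $V_t$, again by division.

Finally, the formula for $\zeta$, with lifts to $Pin(V_t^+)$, defines an integral $O(V_t^+)$-invariant function on $X^+$. The map $\iota$ multiplies $\sigma$ and $\tau$ by fixed elements centralizing $SO(V_t)$. Their lifts centralize the connected group $Spin(V_t)$. So this function pulls back to $\pm\zeta$, with a constant sign. Now apply Lemma 5.2. ∎

**Proposition 5.4.** *For $G=Sp_{2n}$, the classical correspondence maps $R_G$ into $\mathfrak Z_G$.*

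*Proof.* Realize the Weil representation $\omega$ of $G\times O_{2N}$ on $C_c^\infty((F^{2n})^N,\mathbb C)$, with $G$ acting linearly. The orthogonal group acts through its Siegel parabolic and partial Fourier transforms. So both groups preserve the lattice $\omega_\Lambda$ of $\Lambda$-valued functions.

The tuples consisting of a symplectic basis followed by zeros form a closed free $G$-orbit. Restriction to this orbit is a $G$-equivariant surjection
$$\omega_\Lambda\to C_c^\infty(G,\Lambda).$$

If $\pi\otimes\pi^+$ is an irreducible quotient of $\omega$, then the semisimple parameter of $\pi^+$ is the image under $\iota$ of that of $\pi$ [Ku, AG1]. Moreover, irreducible quotients separate the vectors of $\omega$. Indeed $\omega$ is unitarizable and of countable dimension, so it maps to almost every fibre of a direct integral decomposition of its completion.

Let $f\in R_G$ and $v\in\omega_\Lambda$. As a vector for $G$, $v$ lies in finitely many Bernstein components. By Lemma 5.3, choose $f^+$ such that $\iota^*f^+=f$ on these components. Then $fv$ and $f^+v$ have the same image in every irreducible quotient, so $fv=f^+v$.

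By §5.2, $f^+$ acts through $\mathfrak Z_{G^+}$. Hence $fv\in\omega_\Lambda$. So $f$ preserves $\omega_\Lambda$, and therefore preserves $C_c^\infty(G,\Lambda)$. ∎

### 5.4. Proof of Theorem 1

We have constructed $R_G\to\mathfrak Z_G$ and verified (H1)–(H3) for all the groups in Theorem 1. Theorem 2 gives the result over $\overline{\mathbb Z}_\ell$.

For unitary, symplectic and odd orthogonal groups, [DHKM2] proves the conjecture over a localization of $\mathbb Z[\sqrt q^{\,-1}]$. The three rings are products of flat $\mathbb Z[\sqrt q^{\,-1}]$-algebras whose formation commutes with flat base change [DHKM1, DHKM2]. The remaining inclusions of lattices can therefore be checked after each base change $\mathbb Z[\sqrt q^{\,-1}]\to\overline{\mathbb Z}_\ell$. Our isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$ was arbitrary, so all these base changes are covered. ∎

**Corollary 5.5.** *Let $G$ be as in Theorem 1, and let $\ell\ne p$.*

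1. *The map $\mathfrak Z_G\to E_G$ is a split surjection of rings.*
2. *The irreducible quotients of $\Gamma_G\otimes\overline{\mathbb F}_\ell$ are in canonical bijection with the conjugacy classes of semisimple parameters $W_F\to{}^LG(\overline{\mathbb F}_\ell)$.*
3. *A parameter $\phi$ over any $\Lambda$-algebra $A$ defines a family $\pi(\phi)=\Gamma_G\otimes_{R_G}A$ with $\operatorname{Hom}_G(\Gamma_G,\pi(\phi))\cong A$. Each geometric fibre has a unique irreducible quotient, on which $R_G$ acts through the corresponding fibre of $\phi$.*

*Proof.* Part 1 is immediate. By (G1), endomorphisms of each depth component of $\Gamma_G$ commute with base change. The simple quotients of a finitely generated projective object correspond to the simple modules over its endomorphism ring. Finally, the geometric points of $\mathrm{Par}_G/\!/\hat G$ are the semisimple parameters [DHKM1, FS]. Parts 2 and 3 now follow from $E_G=R_G$. ∎
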